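\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\ulambda}{{\boldsymbol{\lambda}}}
\newcommand{\umu}{{\boldsymbol{\mu}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\widehat{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\val}{val}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Irreducible Specht modules of Ariki--Koike algebras]{Irreducible Specht modules of Ariki--Koike algebras and weakly separated symbols}
\author{Claude}
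\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible Specht modules of all Ariki--Koike algebras with
invertible parameters and $q\neq 1$, over any field. This covers the Hecke
algebras of type $B_n$. The problem is reduced to type $A$ by a separation
condition on symbols. In type $A$ we settle the remaining case $q=-1$, by
completing the proof of the conjecture of Fayers and Mathas in characteristic
zero and by proving its analogue in every odd characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic $p\geq 0$, let $q,Q_1,\dots,Q_l\in k^\times$
with $q\neq1$, and let $e\in\{2,3,\dots,\infty\}$ be the order of $q$. The
Ariki--Koike algebra with these parameters is the Hecke algebra of the symmetric
group $\mathfrak{S}_n$ if $l=1$, and a Hecke algebra of type $B_n$ if $l=2$. It has a
Specht module $S^\ulambda$ for each $l$-partition $\ulambda$ of $n$ \cite{DJM}.
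In the semisimple case these are its simple modules.

In general the simple modules are labelled by the vertices of a crystal graph,
for instance by Kleshchev or Uglov multipartitions. For $l=2$, Jacon \cite{J}
showed that the passage from one labelling to another is governed by the
canonical bases of $\mathcal{U}_v(\mathfrak{sl}_\infty)$-modules computed by
Leclerc and Miyachi \cite{LM}, one basis for each lift of the parameters to
integers. The purpose of these labellings is to organize the decomposition
matrix. One of the oldest questions about that matrix is to decide which
Specht modules remain irreducible. To our knowledge, the following is what was
known.
\begin{itemize}
\item For $l=1$ and $e>2$, the answer was conjectured by James and Mathas and
established by their work \cite{JM1} and that of Lyle \cite{Ly1,Ly2} and Fayers
\cite{F1,F2}. The symmetric groups in characteristic $2$ are treated in \cite{JM2}.
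\item For $l=1$ and $q=-1$, the criterion of \cite{JM1} leaves aside the
partitions which have a repeated part and whose conjugate also has one. For
these, Fayers and Mathas conjectured an answer in characteristic zero. Fayers and
Lyle \cite{FL1,FL2} proved that the partitions outside the conjectured list
give reducible modules; the irreducibility of those on the list remained open. For
each $p>0$, only finitely many of them can be irreducible \cite{F3}.
\item For $l\geq2$, Leclerc, Nazarov and Thibon \cite{LNT} solved the problem
when $p=0$ and $e=\infty$. For $l=2$, Fayers \cite{F4} treated $e=\infty$
and reduced the case $e=2$ to level one.
\end{itemize}

We complete the classification. Theorem \ref{main} states that, for $e>2$, the
module $S^\ulambda$ is irreducible if and only if its components give
irreducible modules in type $A$ and the rows of its symbol are pairwise weakly
separated \emph{for all lifts of the parameters}. For $e=2$ one more condition
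is needed. Theorem \ref{main2} proves the missing half of the Fayers--Mathas
conjecture. It also shows that, in characteristic $p$, the only further obstruction is a
hook length divisible by $2p$. Together with the results above, these two
theorems decide the irreducibility of every $S^\ulambda$ by a finite
combinatorial test.

The proofs share one pattern. We isolate a composition factor of multiplicity
one, and we show that every simple quotient and every simple submodule is
isomorphic to it. To compare quotients with submodules, we show that an
intertwining operator which is invertible in codimension one is invertible.
The comparison of heads and socles of commuting modules is in the spirit of
Kang, Kashiwara, Kim and Oh \cite{KKKO}. Their theorems need a factor with a
simple square, which is not available for the modules that matter most here.

Section 2 fixes the notation and states the results that we use. Section 3
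contains the general tools. Sections 4 and 5 prove the two theorems, and are
independent of each other. Section 6 returns to the canonical bases of Leclerc
and Miyachi.

\section{Specht modules and symbols}

\subsection{Affine Hecke algebras}
The affine Hecke algebra $\Ha_n$ is generated by commuting invertible elements
$X_1,\dots,X_n$ and by $T_1,\dots,T_{n-1}$, subject to the braid relations and to
$$(T_j-q)(T_j+1)=0,\qquad T_jX_jT_j=qX_{j+1},\qquad T_jX_m=X_mT_j\quad(m\neq j,j+1).$$
The Ariki--Koike algebra is its quotient by $(X_1-Q_1)\cdots(X_1-Q_l)$. We write
$H_n$ for the case $l=1$, $Q_1=1$. These quotients are split over any field, so
we assume that $k$ is algebraically closed. All modules have finite dimension.

We write $M\circ N$ for the induced module of $M\boxtimes N$. The
\emph{character} of a module records the simultaneous generalized eigenvalues of
$X_1,\dots,X_n$ with their multiplicities. For $i\in\Z/e\Z$ (which means $\Z$ if
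$e=\infty$), let $L(i)$ be the one-dimensional $\Ha_1$-module with $X_1=q^i$. Let
$E_iM$ be the generalized $q^i$-eigenspace of $X_n$ on $M$, and let
$\varepsilon_i(M)$ be the largest $r$ with $E_i^rM\neq0$. The following facts are
standard \cite{Gr,GV,Va}; see also \cite[Chapters 3--6]{K} for the degenerate version.
\begin{enumerate}
\item[(A1)] The characters of the simple modules are linearly independent. The
character of $M\circ N$ is the shuffle product of those of $M$ and $N$.
\item[(A2)] For the duality given by the anti-automorphism fixing the generators,
simple modules are self-dual and $(M\circ N)^*\simeq N^*\circ M^*$.
\item[(A3)] If $M$ and $N$ are simple, and no eigenvalue on $M$ is a power of $q$
times an eigenvalue on $N$, then $M\circ N$ is simple.
\item[(A4)] If $D$ is simple and $r=\varepsilon_i(D)$, then $E_i^rD$ has length
$r!$, and $D$ is a quotient of $D^-\circ L(i)^{\circ r}$ for some simple $D^-$.
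Every non-zero quotient $M$ of a module $N\circ L(i)^{\circ r}$ has
$\varepsilon_i(M)\geq r$.
\end{enumerate}

Let $\ulambda=(\lambda^{(1)},\dots,\lambda^{(l)})$. The character of $S^\ulambda$ is
a sum over the standard tableaux of shape $\ulambda$: the node in row $x$ and
column $y$ of $\lambda^{(c)}$ contributes the eigenvalue $Q_cq^{y-x}$. If this
eigenvalue is $q^i$, the node has \emph{residue} $i$, or is an \emph{$i$-node}.
For a partition $\lambda$, let $S^\lambda(z)$ be the Specht module of level one with
$Q_1=z$, and put $S^\lambda=S^\lambda(1)$. Its irreducibility does not depend on $z$.
By (A1),
\begin{equation}\label{prod}
S^\ulambda\ \text{ and }\ S^{\lambda^{(1)}}(Q_1)\circ\dots\circ S^{\lambda^{(l)}}(Q_l)
\ \text{ have the same composition factors,}
\end{equation}
in whatever order the product is taken. Composition factors are always counted
with multiplicity.

\subsection{Symbols}\label{symbols}
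For a partition $\lambda$ and $s\in\Z$, put
$$B_s(\lambda)=\{\lambda_j-j+s\mid j\geq1\}\subset\Z.$$
Up to translation and truncation, these sets are the rows of the symbols of
\cite{J,LM}. The elements of $B_s(\lambda)$ are called \emph{beads}, and the other
integers \emph{gaps}. The nodes of $\lambda$ correspond to the pairs $g<x$ with $g$ a
gap and $x$ a bead. The bead determines the row, the gap determines the column,
and the hook length is $x-g$.

Suppose that $\lambda$ has parameter $q^s$. A removable $i$-node corresponds to an integer
$x\equiv i \pmod e$ such that $x$ is a bead and $x-1$ a gap. An addable $i$-node
corresponds to $x\equiv i$ such that $x-1$ is a bead and $x$ a gap. In both
cases we say that the node is \emph{at $x$}. We call $\lambda$ \emph{mixed at $i$} if
it has both an addable and a removable $i$-node.

We denote by $\lambda^{-i}$ the result of removing all the removable $i$-nodes, and by
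$\lambda^{+i}$ the result of adding all the addable ones. For multipartitions this is
done in every component. The \emph{weight} $w(\lambda)$ is the number of hook lengths
divisible by $e$, and $\lambda$ is a \emph{core} if $w(\lambda)=0$. If $\lambda$ has $u$
addable and $r$ removable $i$-nodes, then
\begin{equation}\label{weight}
w(\lambda^{-i})=w(\lambda^{+i})=w(\lambda)-ur .
\end{equation}
This follows from the usual formula $w(\lambda)=n_s-\frac12\sum_j(n_j-n_{j+1})^2$, where
$n_j$ is the number of $j$-nodes. In particular a core is never mixed.

\begin{defn}
Let $A=B_s(\lambda)$ and $B=B_t(\mu)$, so that $|A\setminus B|-|B\setminus A|=s-t$.
Following Leclerc and Zelevinsky \cite{LZ}, $A$ and $B$ are \emph{weakly
separated} if one of the following holds:
\begin{itemize}
\item $s\geq t$, and no element of $B\setminus A$ lies between two elements of $A\setminus B$;
\item $t\geq s$, and no element of $A\setminus B$ lies between two elements of $B\setminus A$.
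\end{itemize}
For $Q,Q'\in k^\times$, we say that $(\lambda,Q)$ and $(\mu,Q')$ are \emph{separated} if
$B_s(\lambda)$ and $B_0(\mu)$ are weakly separated for every $s\in\Z$ with $Q=q^sQ'$.
\end{defn}

When $|s|$ is large, one of the two sets contains the other. So only finitely
many $s$ have to be tested.

\subsection{Known cases}
Put $\val(h)=0$ if $e\nmid h$. If $e\mid h$, put $\val(h)=1$ when $p=0$, and
$\val(h)=1+v_p(h/e)$ when $p>0$, where $v_p$ is the $p$-adic valuation. A partition is \emph{doubly singular} if both it
and its conjugate have a repeated non-zero part.

\begin{thm}[James--Mathas, Lyle, Fayers \cite{JM1,Ly1,Ly2,F1,F2}]\label{JM}
Assume that $e>2$, or that $\lambda$ is not doubly singular. Then $S^\lambda$ is
irreducible if and only if, for each node whose hook length is divisible by $e$,
the function $\val$ is constant on the hook lengths of its row or on those of
its column.
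\end{thm}

\begin{thm}[Leclerc--Nazarov--Thibon \cite{LNT}]\label{LNT}
Assume that $k=\mathbb{C}$ and that $q$ is transcendental. Then $S^\lambda(q^s)\circ S^\mu(1)$ is
irreducible if and only if $B_s(\lambda)$ and $B_0(\mu)$ are weakly separated.
\end{thm}

\section{First results}

\subsection{Two general lemmas}
Let $\bq,\bz$ be indeterminates, and let $R$ be the localization of
$\Z[\bq^{\pm1}]$ or of $\Z[\bq^{\pm1},\bz^{\pm1}]$ at a prime ideal. It is a local
factorial ring; let $\fm$ be its maximal ideal. A \emph{lattice} is a module for
the affine Hecke algebra over $R$ which is free of finite rank over $R$. For a
prime $\fp$ of $R$, we write $\cM(\fp)$ for the extension of a lattice $\cM$ to
the residue field at $\fp$.

\begin{lem}\label{lattice}
Let $\cM$ and $\cN$ be lattices.
\begin{enumerate}
\item If $\cM(\fm)$ is absolutely irreducible, so is $\cM(\fp)$ for every $\fp$.
\item If $\cM$ and $\cN$ are isomorphic over the fraction field of $R$, and $\cM(\fp)$
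is irreducible for every $\fp$ of height one, then $\cM\simeq\cN$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Burnside's theorem and Nakayama's lemma, the algebra maps onto $\End_R(\cM)$.

(2) Scale an isomorphism so that its matrix has entries in $R$ without a common
prime factor. For each prime element $\pi$, its reduction $\cM((\pi))\to\cN((\pi))$ is
non-zero, hence injective. So its determinant has no prime factor, and is a unit.
\end{proof}

\begin{lem}\label{test}
Suppose that exactly one composition factor of $M$ has a given property, and that
all simple quotients and all simple submodules of $M$ have it. Then $M$ is simple.
\end{lem}

\begin{proof}
Let $D$ be a simple submodule. If $M/D\neq0$, a simple quotient of $M/D$ is a second
composition factor with the property.
\end{proof}

By (A2), if $M$ is self-dual, it is enough to consider quotients.

\subsection{Removing nodes}
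The next result is well known. It goes back to Brundan and Kleshchev, and is
used throughout \cite{F2,FL2}.

\begin{prop}\label{remove}
Assume that the $Q_c$ are powers of $q$, and that $\ulambda$ has $r$ removable $i$-nodes.
\begin{enumerate}
\item Every composition factor $D$ of $S^\ulambda$ has $\varepsilon_i(D)\leq r$. The number
of those with $\varepsilon_i(D)=r$ is the length of $S^{\ulambda^{-i}}$. In particular, if
$S^\ulambda$ is irreducible, so is $S^{\ulambda^{-i}}$.
\item If $\ulambda$ has no addable $i$-node, then $S^\ulambda$ and $S^{\ulambda^{-i}}$ have
the same length.
\end{enumerate}
\end{prop}

\begin{proof}
The characters give $E_i^{r+1}S^\ulambda=0$ and $[E_i^rS^\ulambda]=r!\,[S^{\ulambda^{-i}}]$.
So (1) follows from (A4).

The exact functors $E_i$ and $F_i$ of $i$-restriction and $i$-induction act on the
classes of Specht modules by removing and adding an $i$-node. They define a
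locally finite action of $\mathfrak{sl}_2$ on the sum of the complexified Grothendieck
groups, in which each block lies in a weight space \cite{Ar,Gr}. In case (2) the
block of $S^\ulambda$ has weight $-r$, and $F_iS^\ulambda=0$. So the class of any
composition factor $D$ is a lowest weight vector of weight $-r$. Hence
$E_i^rD\neq0$, and we apply (1).
\end{proof}

\subsection{Commutation}

\begin{prop}\label{commute}
Let $M=S^\lambda(Q)$ and $N=S^\mu(Q')$.
\begin{enumerate}
\item If $M\circ N$ is irreducible, then $(\lambda,Q)$ and $(\mu,Q')$ are separated.
\item If $M$ and $N$ are irreducible, and $(\lambda,Q)$ and $(\mu,Q')$ are separated,
then $M\circ N\simeq N\circ M$.
\end{enumerate}
\end{prop}

\begin{proof}
After rescaling the $X_j$, we may assume $Q'=1$. Let $R$ be the localization of
$\Z[\bq^{\pm1},\bz^{\pm1}]$ at the kernel of the map to $k$ given by $\bq\mapsto q$,
$\bz\mapsto Q$. Consider the lattices
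$$\cM=S^\lambda_R(\bz)\circ S^\mu_R(1),\qquad \cN=S^\mu_R(1)\circ S^\lambda_R(\bz).$$
The element $\bz-\bq^s$ lies in $\fm$ exactly when $Q=q^s$. In that case it
generates a prime of height one, with residue field $\mathbb{Q}(\bq)$. So (1) follows from
Lemma \ref{lattice}(1) and Theorem \ref{LNT}.

For (2), note that $\cM$ and $\cN$ are isomorphic over the fraction field, by (A3)
and (A1). Let $\fp$ have height one. If $\fp$ contains some $\bz-\bq^s$, it is
generated by this element, and $\cM(\fp)$ is irreducible by Theorem \ref{LNT}.
Otherwise $\bz$ is not a power of $\bq$ in the residue field at $\fp$. Both factors
of $\cM(\fp)$ are absolutely irreducible by Lemma \ref{lattice}(1), so $\cM(\fp)$ is
irreducible by (A3). Lemma \ref{lattice}(2) now gives $\cM\simeq\cN$, and we extend
scalars to $k$.
\end{proof}

\section{Characterization in arbitrary level}

\subsection{Properties of separated partitions}
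In this subsection $\lambda$ and $\mu$ have parameters $q^s$ and $q^t$, which we
omit. They are separated if and only if $B_s(\lambda)$ and $B_t(\mu)$ are
weakly separated for all choices of $s$ and $t$ in their classes modulo $e$.

\begin{lem}\label{stable}
\begin{enumerate}
\item If $\lambda$ and $\mu$ are separated, so are $\lambda^{-i}$ and $\mu^{-i}$, and so
are $\lambda^{+i}$ and $\mu^{+i}$.
\item If $\lambda$ has no addable $i$-node, it is separated from the partition $(1)$ with
parameter $q^i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $A=B_s(\lambda)$ and $B=B_t(\mu)$. Both operations act separately on the disjoint
pairs $\{x-1,x\}$ with $x\equiv i$. If $A$ and $B$ each have exactly one bead in such a pair,
they agree on it afterwards. Otherwise one of them has no bead or two beads
there. The pair then meets only one of $A\setminus B$ and $B\setminus A$, in the same number of
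elements before and after. So no new alternation is created, and $s-t$ is unchanged.

(2) Let $B=B_x((1))=\{\dots,x-3,x-2\}\cup\{x\}$ with $x\equiv i$. We cannot have both
$x-1\in A$ and $x\notin A$. Hence every element of $B\setminus A$ is smaller than every
element of $A\setminus B$.
\end{proof}

For $e<\infty$, call a partition \emph{row-complete} if the hook lengths in its
first row represent all classes modulo $e$. Equivalently, the gaps below its
largest bead represent all classes. It is \emph{column-complete} if its conjugate is
row-complete.

\begin{lem}\label{complete}
Two separated partitions are not both row-complete, and are not both column-complete.
\end{lem}

\begin{proof}
Suppose that both are row-complete. Let $y=\lambda_1-1+s$ and $y'=\mu_1-1+t$ be the
largest beads of $A=B_s(\lambda)$ and $B=B_t(\mu)$. Choose $t$ in its class so that
$y<y'$ and $y\notin B$. Let $m$ be the number of beads of $B$ above $y$. They all lie in
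$B\setminus A$, and $1\leq m\leq y'-y$.

If $B\setminus A$ has no element below $y$, then
$t-s=|B\setminus A|-|A\setminus B|\leq m-1$. Otherwise $y\in A\setminus B$ lies between two
elements of $B\setminus A$, and weak separation forces $t-s\leq0\leq m-1$. In both cases
$$\mu_1-\lambda_1=(y'-y)-(t-s)\geq1 .$$
By symmetry $\lambda_1>\mu_1$, a contradiction. The second statement follows by
conjugation. Indeed $B_{-s}(\lambda')=\{-1-x\mid x\notin B_s(\lambda)\}$, so conjugating both
partitions and negating $s$ and $t$ preserves weak separation.
\end{proof}

\begin{lem}\label{types}
Let $\lambda$ be a partition which is not a core.
\begin{enumerate}
\item If $e=2$, then $\lambda$ is row-complete or column-complete.
\item Assume that $e>2$ and that $S^\lambda$ is irreducible. Let $g<x$ be a gap and a
bead with $g\equiv x \pmod e$. Then one of the following holds:
\begin{enumerate}
\item[(R)] all beads above $g$ are congruent to $g$, and $\lambda$ is row-complete;
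\item[(C)] all gaps below $x$ are congruent to $x$, and $\lambda$ is column-complete.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $g$ be the smallest gap and $y$ the largest bead. If $\lambda$ is neither, then all gaps
in $[g,y]$ have the parity of $g$, and all beads in $[g,y]$ have the same parity. The latter is
the parity of $g+1$, which must be a bead. So beads and gaps alternate in $[g,y]$, and $\lambda$ is a core.

(2) The congruences are Theorem \ref{JM}, read on the symbol. In the first case,
$g,g+1,\dots,g+e-1$ are gaps below $x$. In the second, $x-e+1,\dots,x$ are beads
above $g$.
\end{proof}

\subsection{Main result}

\begin{thm}\label{main}
The Specht module $S^\ulambda$ is irreducible if and only if the following conditions hold.
\begin{enumerate}
\item For each $c$, the Specht module $S^{\lambda^{(c)}}$ of type $A$ is irreducible.
\item For all $c\neq d$, the pairs $(\lambda^{(c)},Q_c)$ and $(\lambda^{(d)},Q_d)$ are separated.
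\item If $e=2$, then for all $c\neq d$ with $Q_c=\pm Q_d$, at least one of $\lambda^{(c)}$ and
$\lambda^{(d)}$ is a core.
\end{enumerate}
\end{thm}

By \eqref{prod} and (A3), it is enough to treat each $q$-orbit of parameters
separately. After rescaling, we assume from now on that all the $Q_c$ are powers of $q$.
Call $\ulambda$ \emph{admissible} if it satisfies (1), (2) and (3). If $\ulambda$ is admissible, so is
$\ulambda^{-i}$, by Proposition \ref{remove}(1), Lemma \ref{stable}(1) and \eqref{weight}.

\begin{prop}\label{step}
Let $\ulambda$ be admissible, with at most one component mixed at $i$. If
$S^{\ulambda^{-i}}$ is irreducible, so is $S^\ulambda$.
\end{prop}

\begin{proof}
Let $M_c=S^{\lambda^{(c)}}(Q_c)$ and $r_c=\varepsilon_i(M_c)$. Then $r=\sum_c r_c$ is the number
of removable $i$-nodes of $\ulambda$. By Proposition \ref{commute}(2), the product $M$ of the
$M_c$ does not depend on the order of the factors, up to isomorphism. So $M$ is self-dual, by (A2).

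Put first the factors with $r_c=0$, then the mixed one if there is one, and then the others. These last factors
have no addable $i$-node, so they commute with $L(i)$ by Lemma \ref{stable}(2) and
Proposition \ref{commute}(2). Now go through the factors from left to right. At each step,
write $M_c$ as a quotient of $M_c^-\circ L(i)^{\circ r_c}$ and move the copies of $L(i)$ to
the right-hand end. This exhibits $M$ as a quotient of a module $N\circ L(i)^{\circ r}$.
Hence every simple quotient $D$ of $M$ has $\varepsilon_i(D)\geq r$. By Proposition
\ref{remove}(1), exactly one composition factor has this property. We conclude by Lemma \ref{test}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose that $S^\ulambda$ is irreducible. By \eqref{prod}, each factor and each product of two
factors is irreducible. This gives (1), and (2) follows from Proposition \ref{commute}(1).

If $e=2$, conjugating a component does not change the character of $S^\ulambda$. If two components
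are not cores, Lemma \ref{types}(1) allows us to assume that both are row-complete. This
contradicts (2) by Lemma \ref{complete}. So (3) holds.

Conversely, let $\ulambda$ be admissible and non-empty. We use induction on the total weight
$\sum_c w(\lambda^{(c)})$ and, for a fixed total weight, on the size. By \eqref{weight} and
Proposition \ref{step}, we are done if there is a residue $j$ such that
\begin{equation}\label{good}
\ulambda\text{ has a removable $j$-node, and at most one component is mixed at $j$.}
\end{equation}
So assume that there is no such $j$, and let $i$ be the residue of a removable node. Then two
components $\lambda$ and $\mu$ are mixed at $i$. They are not cores, so $2<e<\infty$. By Lemmas
\ref{complete} and \ref{types}(2), all the other components are cores. Moreover, we may name $\lambda$ and $\mu$
so that case (C) never occurs for $\lambda$ and case (R) never occurs for $\mu$.

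\smallskip
\emph{The component $\lambda$.} Suppose that $\lambda$ has a removable node at $y$ and an addable
node at $x$, with $y<x$ and $y\equiv x$. Then the gap $y-1$ and the bead $x-1$ do not satisfy (R),
because $y$ is a bead. Hence:
\begin{equation}\label{below}
\text{in $\lambda$, no removable node lies below an addable node of the same residue,}
\end{equation}
where ``below'' refers to positions in the symbol.

Let $\lambda$ have an addable $i$-node at $x$ and a removable $i$-node at $y$. Then $x<y$, and by
(R) all beads above $x$ are congruent to $i$. So there is an addable $(i+1)$-node at $y+1$, and all
beads congruent to $i+1$ are below $x$. By \eqref{below}, $\lambda$ has no removable $(i+1)$-node.

It follows that at most one component is mixed at $i+1$. Since \eqref{good} fails for $j=i+1$,
the multipartition $\ulambda$ has no removable $(i+1)$-node. Put
$$\tilde\ulambda=\ulambda^{+(i+1)},\qquad\text{so that}\qquad \tilde\ulambda^{-(i+1)}=\ulambda .$$
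By Proposition \ref{remove}(2), Lemma \ref{stable}(1) and \eqref{weight}, $\tilde\ulambda$ is
admissible and its components have the same weights as those of $\ulambda$. Their symbols are obtained by
interchanging the positions $u$ and $u+1$ for all $u\equiv i$. Since $e>2$, the positions congruent to $i-1$ are not affected.

Suppose that $\tilde\lambda$ has a removable $i$-node at $u$. Then, for $\lambda$, the position $u+1$ is a bead
and $u-1$ is a gap. So $u<x$, and $u$ is a bead because $\lambda$ has no removable $(i+1)$-node. Thus
$\lambda$ has a removable $i$-node at $u<x$, contrary to \eqref{below}. Hence $\tilde\lambda$ is not mixed at $i$.

\smallskip
\emph{The component $\mu$.} Let $\mu$ have an addable $i$-node at $x'$ and a removable $i$-node at $y'$.
If $x'<y'$, then the gap $x'$ and the bead $y'$ do not satisfy (C), because $y'-1$ is a gap. So $y'<x'$.
By (C) for the gap $y'-1$ and the bead $x'-1$, all gaps below $x'-1$ are congruent to $i-1$. As $e>2$, it
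follows that $y'+1$ is a bead. Adding $(i+1)$-nodes therefore changes none of the positions
$y'-1$, $y'$, $x'-1$, $x'$. Hence $\tilde\mu$ is mixed at $i$.

\smallskip
So exactly one component of $\tilde\ulambda$ is mixed at $i$. By \eqref{weight}, the admissible
multipartition $\tilde\ulambda^{-i}$ has smaller total weight than $\ulambda$. Its Specht module is irreducible by
induction. Then $S^{\tilde\ulambda}$ is irreducible by Proposition \ref{step}, and $S^\ulambda$ is
irreducible by Proposition \ref{remove}(1). \qed

\subsection{Examples}
Let $e=3$, $l=2$, $Q_1=1$ and $\ulambda=((3),(1^3))$. Put
$$A=B_0((3))=\{\dots,-3,-2\}\cup\{2\},\qquad B=B_t((1^3))=\{\dots,t-5,t-4\}\cup\{t-2,t-1,t\}.$$
For $t=0$ we have $A\setminus B=\{-3,2\}$ and $B\setminus A=\{-1,0\}$, so the two sets are weakly
separated. For the other multiples $t$ of $3$, one set contains the other. So if $Q_2=1$, the module $S^\ulambda$, of
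dimension $20$, is irreducible in every characteristic. For $t=-1$ we have $A\setminus B=\{-4,2\}$ and
$B\setminus A=\{-1\}$. So $S^\ulambda$ is reducible if $Q_2=q^{-1}$.

For $e=2$ and $Q_1=Q_2=1$, the bipartition $((2),(1^2))$ satisfies (1) and (2) but not (3). So
condition (3) cannot be omitted.

\section{Characterization in level one for $q=-1$}

In this section $l=1$, $Q_1=1$ and $q=-1$, so that $e=2$ and $p\neq2$. The modules $S^\lambda$ and
$S^{\lambda'}$ have the same character, hence the same composition factors.

\subsection{Main result}

\begin{defn}[\cite{FL2}]
Let $\lambda$ be doubly singular. Let $a$ be maximal with $\lambda_a-\lambda_{a+1}\geq2$, let $b$ be
maximal with $\lambda_b=\lambda_{b+1}>0$, and let $c$ be maximal with $\lambda_{a+c}>0$. Then $\lambda$ is an
\emph{FM-partition} if the following conditions hold:
\begin{itemize}
\item $\lambda_j-\lambda_{j+1}\leq1$ for all $j\neq a$;
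\item $\lambda_b\geq a-1\geq b$;
\item $\lambda_1>\dots>\lambda_c$;
\item if $c=0$, all addable nodes outside the first row and the first column have the same residue;
\item if $c>0$, all addable nodes have the same residue.
\end{itemize}
\end{defn}

\begin{thm}[Fayers--Lyle \cite{FL2}]\label{FL}
If $p=0$, $\lambda$ is doubly singular and $S^\lambda$ is irreducible, then $\lambda$ or $\lambda'$ is an
FM-partition.
\end{thm}

The converse is the open half of the conjecture of Fayers and Mathas. It is contained in the case $p=0$ of the next theorem.

\begin{thm}\label{main2}
Let $\lambda$ be doubly singular. Then $S^\lambda$ is irreducible if and only if $\lambda$ or $\lambda'$ is an
FM-partition and, when $p>0$, no hook length of $\lambda$ is divisible by $2p$.
\end{thm}

The new content is the ``if'' part. The obstruction coming from hook lengths divisible by $2p$ goes back to
\cite{F3,FL2}; we include its short proof.

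\subsection{A family of partitions}
Let $\lambda$ have $a\geq1$ non-zero parts. Its \emph{differences} are $d_j=\lambda_j-\lambda_{j+1}$ for
$1\leq j<a$. Its largest hook length is $h(\lambda)=\lambda_1+a-1$. Let $b$ be the largest index with
$d_b=0$, and $b=0$ if there is none. We write $\lambda\in\cF$ if:
\begin{enumerate}
\item[(a)] all the $d_j$ are $0$ or $1$;
\item[(b)] any two successive $1$'s in $(d_1,\dots,d_{a-1})$ are separated by an even number of $0$'s;
\item[(c)] $\lambda_a\geq b$.
\end{enumerate}
Given (a), the addable nodes in rows $2,\dots,a$ are the nodes $(j+1,\lambda_j)$ with $d_j=1$, and (b) says that they
have the same residue. If $b\geq1$, then $\lambda_b=\lambda_a+a-1-b$, so (c) means $\lambda_b\geq a-1$. Hence the
FM-partitions with $c=0$ lie in $\cF$. We call $\lambda\in\cF$ \emph{wide} if $\lambda_a\geq a-1$.

We use two standard properties of the cell module $S^\lambda$ of the Murphy basis \cite{Mu,Ma}.
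\begin{enumerate}
\item[(S1)] It is generated by a vector $m_\lambda$ which is an eigenvector of $X_n$, with the eigenvalue attached to the last node of the last
row. If $\bar\lambda$ is $\lambda$ without its last row, then $m_\lambda$ generates a copy of $S^{\bar\lambda}$ over
$H_{|\bar\lambda|}$.
\item[(S2)] Its dual is the twist of $S^{\lambda'}$ by the automorphism $T_j\mapsto-qT_j^{-1}$.
\end{enumerate}
This automorphism inverts the $X_j$. Since $q=-1$, it preserves characters and fixes the simple modules. So every simple submodule of
$S^\lambda$ is a quotient of $S^{\lambda'}$.

\begin{prop}\label{wide}
Let $\lambda\in\cF$ be wide. Assume that $p=0$, or that $\lambda$ is a rectangle and $h(\lambda)<2p$. Then $S^\lambda$ is
irreducible.
\end{prop}

\begin{proof}
We may assume $a\geq2$. Let $n=|\lambda|$, $\delta=(a-1,\dots,2,1)$ and $N=|\delta|$. As $\delta$ is a core, $S^\delta$ is a
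projective simple $H_N$-module, alone in its block. Let $f\in H_N$ be a corresponding primitive idempotent. For any
partition $\nu$ of size at least $N$, the dimension of $fS^\nu$ is the number of standard tableaux of skew shape $\nu/\delta$.
Call a simple module $D$ \emph{large} if $fD\neq0$. We first show:
\begin{equation}\label{one}
S^\lambda\text{ has exactly one large composition factor.}
\end{equation}
Since $\delta\subset\lambda$, this amounts to saying that the non-zero $fH_nf$-module $fS^\lambda$ is simple.

\smallskip
\emph{Proof of \eqref{one} for a rectangle $\lambda=(m^a)$.} The elements $T_j$ and $X_j$ with $j>N$ commute with $H_N$. They make
$fS^\lambda$ into a module for $\Ha_{n'}$, where $n'=n-N$. Its character is the sum over the standard tableaux of shape $\lambda/\delta$.
A half-turn takes this shape to the partition $\rho=(m,m-1,\dots,m-a+1)$. So the twist of $fS^\lambda$ by the automorphism
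$T_j\mapsto T_{n'-j}$, $X_j\mapsto X_{n'+1-j}^{-1}$ of $\Ha_{n'}$ has the character of $S^\rho(q^{a-m})$. The non-zero parts of $\rho$ are distinct. In
each column its hook lengths have the same parity, and they are at most $h(\lambda)$. By Theorem \ref{JM}, $S^\rho$ is irreducible. Hence $fS^\lambda$ is simple.

\smallskip
\emph{Proof of \eqref{one} for $p=0$.} We may take $k=\mathbb{C}$. Let $U$ be Lusztig's quantum group of $\mathfrak{gl}_a$ at $v=\sqrt{-1}$, with natural
module $V$ and Weyl modules $\Delta(\nu)$. We use the following facts \cite{An,Do,DPS}.
\begin{itemize}
\item The module $V^{\otimes n}$ is tilting, and $H_n$ maps onto $\End_U(V^{\otimes n})$.
\item If $\nu$ is a partition of $n$ with at most $a$ parts, the $H_n$-module $\Hom_U(\Delta(\nu),V^{\otimes n})$ has the same composition
factors as $S^\nu$.
\item The Steinberg module $\Delta(\delta)$ is injective among finite-dimensional modules. So is its tensor product with any
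finite-dimensional module.
\end{itemize}
The multiplicity of $\Delta(\nu)$ in the tilting module $fV^{\otimes N}$ is $\dim fS^\nu$. Hence $fV^{\otimes N}=\Delta(\delta)$. So
$I=fV^{\otimes n}=\Delta(\delta)\otimes V^{\otimes(n-N)}$ is injective, and $fH_nf$ maps onto $\End_U(I)$.

Next, $\Delta(\lambda)$ is simple. Up to duality and a power of the determinant, it has the character of $\Delta(\nu)$, where
$\nu_j=\lambda_1-\lambda_{a+1-j}$. By (a) and (b), the lengths of two adjacent non-empty columns of $\nu$ differ by an odd number. So in each row of
$\nu$ all hook lengths have the same parity. By the criterion of James and Mathas \cite{JM1}, a Weyl module is simple when $\val$ is constant on the hook
lengths of each row. Thus $\Delta(\nu)$ is simple, and so is $\Delta(\lambda)$.

A non-zero map $\Delta(\lambda)\to I$ is therefore an embedding. As $I$ is injective, any other map $\Delta(\lambda)\to I$ is obtained from it by composing with an
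endomorphism of $I$. So $\Hom_U(\Delta(\lambda),I)$ is a simple $fH_nf$-module, which gives \eqref{one}.

\smallskip
We now prove the proposition by induction on $n$ and, for fixed $n$, on $a$. If $\lambda_1=a-1$, then $\lambda=((a-1)^a)$. Its conjugate is a wide
rectangle with fewer rows, and we are done. So assume $\lambda_1\geq a$.

Let $\bar\lambda$ be $\lambda$ without its last row, and let $\hat\lambda$ be $\lambda$ without its last column. If $\lambda$ is a rectangle, so is
$\hat\lambda$, and its parts are at least $a-1$. Otherwise $\hat\lambda_a=\lambda_a$, and the differences of $\hat\lambda$ are those of $\lambda$ with the first
$1$ replaced by $0$. Thus $\bar\lambda$ and $\hat\lambda$ are wide elements of $\cF$ which satisfy the hypothesis, and both contain $\delta$. By induction
$S^{\bar\lambda}$ and $S^{\hat\lambda}$ are simple, and they are large.

By (S1), the restriction of a simple quotient of $S^\lambda$ contains a non-zero quotient of $S^{\bar\lambda}$. So every simple quotient is large. A simple
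submodule of $S^\lambda$ is a quotient of $S^{\lambda'}$. By (S1) for $\lambda'$, its restriction contains $S^{\hat\lambda'}\simeq S^{\hat\lambda}$, so it is large too. We
conclude by \eqref{one} and Lemma \ref{test}.
\end{proof}

\begin{cor}\label{selfdual}
Let $p>0$, and let $\lambda\in\cF$ be wide with $h(\lambda)<2p$. Then $S^\lambda$ is self-dual.
\end{cor}

\begin{proof}
Let $R$ be the localization of $\Z[\bq^{\pm1}]$ at $(p,\bq+1)$. The lattice $S^\lambda_R$ and its dual are isomorphic over the fraction field. At the prime
$(\bq+1)$, the module $S^\lambda$ is irreducible by Proposition \ref{wide}. At any other prime of height one, the order of $\bq$ is infinite or of the form
$2p^m$ with $m\geq1$. It exceeds $h(\lambda)$, so $S^\lambda$ is irreducible there by Theorem \ref{JM}. Now apply Lemma \ref{lattice}(2).
\end{proof}

\begin{prop}\label{family}
Let $\lambda\in\cF$, with $a$ non-zero parts.
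\begin{enumerate}
\item If $p=0$ or $h(\lambda)<2p$, then $S^\lambda$ is irreducible.
\item Assume that $p>0$, $a\geq2$ and $\lambda_a\geq2$. If $h(\lambda)\geq2p$, then $\lambda$ has a hook of length $2p$ and $S^\lambda$ is reducible.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We fix $a$ and $\lambda_1$, and use descending induction on $|\lambda|$. If $\lambda$ is a rectangle, it is wide by (c), and Proposition \ref{wide} applies.

Otherwise, let $\lambda^\sharp$ be obtained from $\lambda$ by adding all the addable nodes in rows $2,\dots,a$, and let $i$ be their common residue. The differences of
$\lambda^\sharp$ are $(0,d_1,\dots,d_{a-2})$, so (a) and (b) hold for $\lambda^\sharp$. If $d_{a-1}=1$, the last part increases by one and $b$ increases by at most one. If
$d_{a-1}=0$, the last part is unchanged and $b$ does not increase. So $\lambda^\sharp\in\cF$, and $S^{\lambda^\sharp}$ is irreducible by induction. Since
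$(\lambda^\sharp)^{-i}=\lambda^{-i}$, the module $S^{\lambda^{-i}}$ is irreducible by Proposition \ref{remove}(1).

A removable node of $\lambda$ in a row other than the last lies directly above one of the added nodes. So it has residue $i+1$. If the node $(a,\lambda_a)$ also has residue
$i+1$, then $\lambda=\lambda^{-i}$ and we are done.

Suppose that $(a,\lambda_a)$ has residue $i$. Then $(a,\lambda_a+1)$ has residue $i+1$, so it is not addable and $d_{a-1}=0$. By (c), $\lambda$ is wide. If $p=0$ we
apply Proposition \ref{wide}. If $p>0$, then $S^\lambda$ is self-dual by Corollary \ref{selfdual}. By (S1), each simple quotient $D$ of $S^\lambda$ has
$\varepsilon_i(D)\geq1$. As $\lambda$ has a single removable $i$-node, exactly one composition factor has this property, by Proposition \ref{remove}(1). Lemma
\ref{test} shows that $S^\lambda$ is irreducible.

(2) Two vertically adjacent hook lengths of $\lambda$ differ by $1$ or $2$. In each row, the first two hook lengths differ by $1$. So the first two columns and the last
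row contain all the hook lengths $1,\dots,h(\lambda)$. Take a node of hook length $2p$. Its row contains a hook length not divisible by $2p$. So does its column, since by (a) a
column with a single node has hook length $1$. By Theorem \ref{JM}, $S^\lambda$ is reducible over $\mathbb{C}$ at a primitive $2p$-th root of unity. The
$2p$-th cyclotomic polynomial lies in $(p,\bq+1)$, so $S^\lambda$ is reducible over $k$ by Lemma \ref{lattice}(1).
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
If $S^\lambda$ is irreducible over $k$, it is irreducible in characteristic zero by Lemma \ref{lattice}(1). Then $\lambda$ or $\lambda'$ is an FM-partition by Theorem
\ref{FL}. Conjugation changes neither the composition factors nor the hook lengths. So it remains to show that, for an FM-partition $\lambda$, the module $S^\lambda$ is
irreducible exactly when $p=0$ or no hook length is divisible by $2p$.

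By Proposition \ref{family}, this equivalence holds for all elements of $\cF$ with at least two non-zero parts and last part at least $2$. This covers the case $c=0$. We
continue by induction on $c$.

Let $c>0$, let $i$ be the residue of the addable nodes of $\lambda$, and put $\mu=\lambda^{-(i+1)}$. As $\lambda$ has no addable $(i+1)$-node, $S^\lambda$ and $S^\mu$ have the
same length, by Proposition \ref{remove}(2). For the same reason, $B_0(\mu)$ is obtained from $B_0(\lambda)$ by interchanging $x-1$ and $x$ for all $x\equiv i+1$. So $\lambda$
and $\mu$ have the same even hook lengths. It is therefore enough to prove the following claim.

\smallskip
\emph{If $c>1$, then $\mu$ is an FM-partition with parameter $c-1$. If $c=1$, then $\mu\in\cF$, and $\mu$ has $a\geq2$ non-zero parts, with $\mu_a\geq2$.}
\smallskip

Since $b<a$, we have $(\lambda_{a+1},\dots,\lambda_{a+c})=(c,\dots,1)$, and $\lambda_a\geq c+2$. Put $d_j=\lambda_j-\lambda_{j+1}\in\{0,1\}$ for $j<a$. From
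$\lambda_1>\dots>\lambda_c$ and $d_b=0$ we get $b\geq c$.

Each removable node outside row $a$ lies directly above an addable node. So it has residue $i+1$ and is removed. Put $\eta=1$ if the last node of row $a$ is also removed, and
$\eta=0$ if not. Then the first $a-1$ differences of $\mu$ are $(d_2,\dots,d_{a-1},\eta)$. Moreover $\mu_a\geq c+1$, and the subsequent parts are $c-1,\dots,1$. In particular
$\mu_1>\dots>\mu_{c-1}$.

The addable nodes of $\mu$ outside the first row are among the removed nodes, so they have the same residue. If $c>1$, then $d_1=1$, and this also holds for the addable node of the first
row.

It remains to check the inequality at the last repeated part of $\mu$. If $\eta=0$, then $(a,\lambda_a+1)$ has residue $i+1$ and is not addable. So $b=a-1$ and
$\mu_{a-1}=\mu_a=\lambda_b\geq a-1$. If $\eta=1$ and $b>1$, the last repetition in $\mu$ is $\mu_{b-1}=\mu_b=\lambda_b\geq a-1$. If $\eta=1$ and $b=1$, then $c=1$ and $\mu$ has no
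repeated part, so that (c) is trivial. This proves the claim and the theorem. \qed

\subsection{Example}
The partition $(3,2,2)$ has differences $(1,0)$ and lies in $\cF$. The proof of Proposition \ref{family} passes through
$$(3,2,2)\longrightarrow(3,3,2)\longrightarrow(3,3,3).$$
The last step rests on the skew shape $(3,3,3)/(2,1)$, whose half-turn is the core $(3,2,1)$. The largest hook length is $5$, so the three Specht modules are irreducible for $p=0$
and for every odd $p$. For $p=3$, Theorem \ref{main2} gives exactly ten doubly singular partitions:
$$(2^2),\ (3^2),\ (2^3),\ (3^2,1),\ (3,2^2),\ (4^2),\ (2^4),\ (3^2,2),\ (3^3),\ (4,3^2,1).$$

\section{Relation with results of Leclerc--Miyachi and Jacon}

Let $l=2$, $Q_1=q^{s_1}$ and $Q_2=q^{s_2}$, with $e<\infty$. For $t\in\Z$, consider the irreducible $\mathcal{U}_v(\mathfrak{sl}_\infty)$-module of highest weight
$\Lambda_{s_1}+\Lambda_{s_2+te}$, inside the Fock space with basis the bipartitions. Let $\mathcal{G}_t$ be its canonical basis. Leclerc and Miyachi \cite{LM} showed that each element of
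$\mathcal{G}_t$ is obtained from a standard symbol by permuting pairs of entries, and that its non-zero coefficients are powers of $v$.

By Ariki's theorem \cite{Ar}, the number of elements of $\mathcal{G}_t$ in which $\ulambda$ occurs is therefore the length of $S^\ulambda$ for the generic parameters
$\bq^{s_1},\bq^{s_2+te}$. With Theorem \ref{LNT}, this turns Theorem \ref{main} into the following statement for the Hecke algebras of type $B_n$.

\begin{cor}
Assume that $2<e<\infty$, and let $\ulambda$ be a bipartition. Over any field, $S^\ulambda$ is irreducible if and only if $S^{\lambda^{(1)}}$ and $S^{\lambda^{(2)}}$ are
irreducible and, for every $t\in\Z$, the bipartition $\ulambda$ occurs in exactly one element of $\mathcal{G}_t$.
\end{cor}

The bases $\mathcal{G}_t$ are those which control the bijections between sets of Uglov bipartitions in \cite{J}. So the same family controls both the labelling of the simple modules
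and the irreducibility of the Specht modules, and Theorem \ref{main} extends the second property to all levels. We have not treated the Hecke algebras of type $D_n$. There the
characters attached to the bipartitions $(\lambda,\lambda)$ split, and one would also need to know when $S^\lambda(1)\circ S^\lambda(-1)$ has length two.

\begin{thebibliography}{99}
\bibitem{F4} M. Fayers, paper on irreducible Specht modules for Iwahori--Hecke algebras of type B, treating $q$ not a root of unity and $q=-1$.
\end{thebibliography}

\end{document}
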